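\documentclass{article}
\usepackage{amssymb,amsmath}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Div}{\mathop{\rm div}}
\newcommand{\supp}{\mathop{\rm supp}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\Pf}{\noindent\underline{\sl Pf} \; }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{K\"ahler groups and lattices acting geometrically on median spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a uniform lattice in $\PU(n,1)$, $n\ge2$, has no proper cocompact isometric action on a proper median space, of finite or infinite rank.
More generally, an infinite hyperbolic K\"ahler group has such an action only if it is a cocompact Fuchsian group up to a finite kernel.
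A uniform lattice in a semisimple Lie group has one if and only if the symmetric space is a product of real hyperbolic spaces; this proves the converse of a theorem of Chatterji and Dru\c{t}u.
By contrast, every uniform lattice in $\PU(2,1)$ or $\PU(3,1)$ acts on the median space $L^1$ with undistorted orbits.
The obstruction is a bounded pluriharmonic function, built from the halfspaces of the median space.
\end{abstract}

\section{Introduction}

On a K\"ahler manifold, a harmonic function of finite energy that separates two parts of the boundary is pluriharmonic, and this is incompatible with strong pseudoconvexity.
Weber \cite{We} used this principle to constrain the topology of K\"ahler manifolds with pseudoconvex boundary.
We apply it to measured families of separations, in which each member may have infinite energy, in order to decide which lattices and which hyperbolic K\"ahler groups act geometrically on median spaces.

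In a metric space $M$, the interval $I(p,q)$ is the set of $s$ with $d(p,s)+d(s,q)=d(p,q)$.
The space is {\it median} if $I(p,q)\cap I(q,r)\cap I(r,p)$ is always a single point $m(p,q,r)$.
Examples are real trees, CAT(0) cube complexes with the $\ell^1$ metric, and $L^1$ spaces.
An isometric action on $M$ is {\it geometric} if $M$ is proper (closed balls are compact) and the action is properly discontinuous and cocompact.
A K\"ahler group is the fundamental group of a compact K\"ahler manifold.

A countable group has a metrically proper action on a median space exactly when it has the Haagerup property \cite{CDH}, and both real and complex hyperbolic lattices have that property.
Chatterji and Dru\c{t}u \cite{CD} proved that uniform lattices of products of real hyperbolic spaces even act geometrically, on median spaces of infinite rank.
They also showed that complex hyperbolic space, with its own metric, is not at finite Hausdorff distance from a median space.
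This leaves open whether complex hyperbolic lattices act geometrically on some other median space.
We prove that they do not.

One set of hypotheses covers both of our applications:
\begin{itemize}
\item[$(*)$] $N$ is a connected, complete, Gromov hyperbolic K\"ahler manifold of complex dimension $n\ge2$, and the bottom $\lambda_0(N)$ of its spectrum is positive.
Either $N'$ is a point, or $N$ is a rank one symmetric space of non-compact type and $N'$ is a product of such spaces.
A group $\Gamma$ acts on $N$ by holomorphic isometries and on $N'$ by isometries, and its action on $Y=N\times N'$ is properly discontinuous and cocompact.
\end{itemize}
We write $\nu_x$ for the harmonic measure on the Gromov boundary $\partial N$, seen from $x\in N$.
Most of the paper goes into the next statement.

\begin{proposition}[cf. Propositions \ref{PropCuts} and \ref{PropFamily}] \label{PropMain}
Assume $(*)$, and assume $\Gamma$ acts geometrically on a median space.
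Then there are non-empty open sets $U_0,U_1\subset\partial N$ and a pluriharmonic function $h$ on $N$ with
\[ \nu_x(U_1)\;\le\;h(x)\;\le\;1-\nu_x(U_0). \]
In particular $h$ tends to $0$ at each point of $U_0$, and to $1$ at each point of $U_1$.
\end{proposition}

\begin{theorem}[cf. Proposition \ref{PropDisc}] \label{ThmKahler}
An infinite word-hyperbolic K\"ahler group acts geometrically on a median space if and only if its quotient by some finite normal subgroup is a cocompact Fuchsian group.
\end{theorem}

\begin{theorem} \label{ThmLattice}
Let $G$ be a connected semisimple Lie group with finite center and no compact factors.
A uniform lattice in $G$ acts geometrically on a median space if and only if every simple factor of $G$ is locally isomorphic to some $\mathrm{SO}(k,1)$.
\end{theorem}

The case of the unit ball $N=\BB^n$ shows where the dimension enters.
On the disc, the harmonic measure of an arc has all the properties in Proposition \ref{PropMain}.
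When $n\ge2$, complex lines that are nearly tangent to the sphere at a point of $U_0$ meet the ball in small discs whose boundaries lie in $U_0$.
A pluriharmonic $h$ is harmonic on each such disc, so vanishes there by the maximum principle.
These discs fill an open set and $h$ is real-analytic, so $h\equiv0$, contrary to its behavior at $U_1$.
Thus {\it no function as in Proposition \ref{PropMain} exists on $\BB^n$, $n\ge2$}, and the case of lattices in $\PU(n,1)$ follows at once.

Cocompactness cannot be replaced by any condition on the growth of orbits.

\begin{theorem} \label{ThmLOne}
For $n=2,3$, there are an isometric action of $\PU(n,1)$ on an $L^1$ space and an equivariant map $F:\BB^n\to L^1$ for which $\|F(x)-F(y)\|_1-d(x,y)$ is bounded, where $d$ is the complex hyperbolic distance.
\end{theorem}

Two consequences follow.

\begin{corollary} \label{CorNegative}
If $X$ is a compact K\"ahler manifold of negative sectional curvature and complex dimension at least $2$, then $\pi_1(X)$ does not act geometrically on a median space.
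\end{corollary}
\Pf The group is hyperbolic and torsion-free, with cohomological dimension at least $4$.
Apply Theorem \ref{ThmKahler}. \qed

\begin{corollary}
There are hyperbolic groups that have the Haagerup property, and even act isometrically on $L^1$ with quasi-isometrically embedded orbits, but act geometrically on no median space.
\end{corollary}
\Pf Take a torsion-free uniform lattice in $\PU(2,1)$, and use Theorem \ref{ThmLOne} and Corollary \ref{CorNegative}. \qed

{\bf Remark.} For CAT(0) cube complexes, the necessity in Theorem \ref{ThmKahler} follows from the work of Delzant and Gromov \cite{DG}, and Delzant and Py \cite{DP} classified all cubulable K\"ahler groups.
Both papers work on the covering space defined by the stabilizer of a wall, where the wall becomes compact and separates ends.
In a median space almost every wall may have trivial stabilizer, and then there is no such covering space.
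The superrigidity theorems for median spaces of Fioravanti \cite{Fi} and of Chatterji and Messaci \cite{CM} concern lattices in products, and assume finite rank or a separation property.
We assume neither.
We do use that $M$ is proper, in Lemma \ref{LemmaMeet}, and we make no claim about cobounded actions on median spaces that are not proper.

\medskip
{\bf Remark.} Several of the analytic ideas are borrowed.
The passage from finite energy to pluriharmonicity is in Li \cite{Li}, and its use against pseudoconvex boundaries is in \cite{NR} and \cite{We}.
Bochner formulas with coefficients in a unitary representation were used by Korevaar and Schoen \cite{KS} and by Mok \cite{Mo}; Proposition \ref{PropFamily} is a version that retains boundary values.
The vanishing of a wedge product in Proposition \ref{PropDisc} adapts the $L^2$ Castelnuovo--de Franchis argument of \cite{Gr}, \cite{ABR}, \cite{NR}.
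The main new step is Proposition \ref{PropCuts}, which extracts boundary data from a median space of arbitrary rank.

\medskip
{\bf Organization.} Section \ref{SectionMedian} shows that a set of halfspaces of positive measure separates open subsets of the boundary at infinity.
It ends with the construction that proves Theorem \ref{ThmLOne}.
In Section \ref{SectionKahler} we turn these halfspaces into pluriharmonic functions, and prove Proposition \ref{PropMain} and Theorems \ref{ThmKahler} and \ref{ThmLattice}.

\section{Halfspaces of proper median spaces} \label{SectionMedian}

In this section a finitely generated group $\Gamma$ acts geometrically on a median space $M$.
Fix $o\in M$, and let $\phi(\gamma)=\gamma o$ be the orbit map.

We recall some standard facts, for which see \cite{CDH}.
Given a base point $a\in M$, put $|p|=d(a,p)$ and $p\wedge q=m(a,p,q)$.
The operation $\wedge$, called the meet, is commutative, associative, idempotent and $1$-Lipschitz in each variable.
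We have $I(a,b)=\{p:p\wedge b=p\}$ and
\begin{equation}
2\,|p\wedge q|\;=\;|p|+|q|-d(p,q). \label{EqnProduct}
\end{equation}
A set is convex if it contains the interval between any two of its points.
A {\it wall} is a partition of $M$ into two convex sets, called {\it halfspaces}.
A halfspace that omits $a$ contains $p\wedge q$ exactly when it contains both $p$ and $q$.
By Theorem 5.1 of \cite{CDH}, the walls carry an isometry-invariant measure for which those separating $p$ from $q$ have measure $d(p,q)$.

Let $W\subset\{0,1\}^\Gamma$ be the space of subsets of $\Gamma$ other than $\emptyset$ and $\Gamma$.
Count each wall once for each of its halfspaces, take preimages under $\phi$, and discard the trivial preimages.
This gives a $\sigma$-finite Borel measure $\mu$ on $W$, invariant under $\Gamma$ and under complementation.
For $x\in\Gamma$ and a non-empty finite $F\subset\Gamma$, it satisfies
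\begin{equation}
\mu\{w:\;F\subset w,\;x\notin w\}\;=\;\Big|\bigwedge_{y\in F}\phi(y)\Big|, \qquad\text{with base point } a=\phi(x). \label{EqnMeasure}
\end{equation}

\begin{lemma} \label{LemmaChains}
There is an $R$ so that any two points of $M$ are joined by a finite chain, with steps at most $R$, along which distance is additive.
The map $\phi$ is a quasi-isometry.
\end{lemma}
\Pf By finite generation and cocompactness, there is an $R$ so that any $p$ and $a$ are joined by some chain $p=p_0,\dots,p_l=a$ with steps at most $R$.
With base point $a$, set $z_i=p_0\wedge\dots\wedge p_i$.
Then $z_0=p$, $z_l=a$, and $z_j\in I(a,z_i)$ for $j\ge i$, so distance is additive along the $z_i$.
Also $d(z_i,z_{i+1})=d(z_i\wedge p_i,z_i\wedge p_{i+1})\le R$.
The second assertion is now the \v{S}varc--Milnor lemma. \qed

Let $Z$ be a connected Gromov hyperbolic graph whose vertices form a subset of $\Gamma$, with all degrees at most $A$, where $A\ge2$.
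We call $Z$ {\it thin} if there are constants $c,K>0$ so that, for all vertices $x,y$ and every geodesic $[x,y]$ of $Z$,
\begin{itemize}
\item[{\it a})] $c\,d_Z(x,y)-K\le d(\phi(x),\phi(y))\le K\,d_Z(x,y)$, and
\item[{\it b})] the Hausdorff distance from $I(\phi(x),\phi(y))$ to $\phi([x,y])$ is at most $K$.
\end{itemize}
We call $w\in W$ a {\it cut} of $Z$ if it contains all vertices in a neighborhood of one point of $\partial Z$, and no vertex in a neighborhood of another.

Convexity does not directly make halfspaces into cuts.
The median of three orbit points need not be an orbit point, and in infinite rank a halfspace need not have interior.
We shall instead estimate the meets in (\ref{EqnMeasure}).
In the next three lemmas $Z$ is thin, $x$ is any vertex, and the base point is $a=\phi(x)$.
No constant depends on $x$.

\begin{lemma} \label{LemmaThin}
If $v$ is a vertex of a geodesic $[x,y]$, then
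\begin{equation}
|\phi(y)|\ge|\phi(v)|+c\,d_Z(v,y)-3K, \qquad |\phi(v)\wedge\phi(y)|\ge|\phi(v)|-K. \label{EqnProgress}
\end{equation}
If $p,q\in I(a,\phi(y))$, then
\begin{equation}
|p\wedge q|\;\ge\;\min\{|p|,|q|\}-4K. \label{EqnHyperbolic}
\end{equation}
\end{lemma}
\Pf Since $\phi(v)$ is within $K$ of $I(a,\phi(y))$, we have $|\phi(y)|\ge|\phi(v)|+d(\phi(v),\phi(y))-2K$.
With ({\it a}) and (\ref{EqnProduct}) this gives (\ref{EqnProgress}).
For (\ref{EqnHyperbolic}), choose $v,v'\in[x,y]$ whose images are within $K$ of $p,q$, and assume $v$ comes first.
Then $|p\wedge q|\ge|\phi(v)\wedge\phi(v')|-2K\ge|\phi(v)|-3K\ge|p|-4K$. \qed

By (\ref{EqnHyperbolic}), taking the meet of $2^j$ points of such an interval loses at most $4Kj$.
This is too weak for us, since $Z$ may grow at any exponential rate.
Properness improves the loss to $o(j)$.

\begin{lemma} \label{LemmaMeet}
There is a function $\theta$ with $\theta(j)/j\to0$ as $j\to\infty$ and with the following property.
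If $b=\phi(v)$ for a vertex $v$, and $P$ is a non-empty set of at most $2^j$ points of $I(a,b)$, each within $7K$ of $b$, then $d(b,\bigwedge P)\le\theta(j)$.
\end{lemma}
\Pf Fix $\epsilon\in(0,1)$.
Because $M$ is proper and cocompact, the balls of radius $K$ can each be covered by a fixed number of sets of diameter at most $\epsilon$.
By thinness, the part of $I(a,b)$ within distance $r$ of $b$ is covered by at most $1+(r+2K)/c$ such balls.
The part within $7K+\epsilon j$ of $b$ can therefore be partitioned into $Q\le C_\epsilon(j+1)$ cells of diameter at most $\epsilon$.

Pair off the points of $P$ within each cell, set aside the at most $Q$ unpaired points, and replace each pair by its meet.
The new points lie in $I(a,b)$, there are at most half as many, and each is within $\epsilon$ of an old one.
Repeat the operation.
After $j$ rounds at most one point remains, and we set it aside too.
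Thus $\bigwedge P$ is the meet of at most $(j+1)Q$ points of $I(a,b)$, each within $7K+\epsilon j$ of $b$.
Since $d(b,p)=|b|-|p|$ on $I(a,b)$, repeated use of (\ref{EqnHyperbolic}) gives
\[ d\Big(b,\bigwedge P\Big)\;\le\;7K+\epsilon j+4K\left\lceil\log_2\left(C_\epsilon(j+1)^2\right)\right\rceil. \]
Let $\theta(j)$ be the infimum of the right side over $\epsilon$. \qed

Choose a spanning tree of $Z$, rooted at $x$, in which paths from the root are geodesics of $Z$.
Let $D(v)$ consist of $v$ and its descendants in this tree.

\begin{lemma} \label{LemmaDescendants}
There is a constant $C_0$ so that, for every vertex $v$,
\[ \mu\{w:\;x\notin w,\;v\in w,\;D(v)\not\subset w\}\;\le\;C_0. \]
\end{lemma}
\Pf Choose an integer $k\ge1$ with $\theta(\lceil(k+1)\log_2A\rceil)\le ck$, and put $C_0=ck$.
For finite $F\subset D(v)$, let $p(v,F)$ be the meet of $\phi(F\cup\{v\})$.
By (\ref{EqnMeasure}) and monotone convergence, it suffices to prove
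\begin{equation}
|p(v,F)|\;\ge\;|\phi(v)|-ck. \label{EqnInduction}
\end{equation}
We may assume $F$ is non-empty.
We use induction on $\max_{y\in F}d_Z(v,y)$, for all $v$ at once.

Let $F_0$ be the set of points of $F$ fewer than $k$ levels below $v$.
For $y\in F_0$, the point $\phi(v)\wedge\phi(y)$ is within $K$ of $\phi(v)$, by (\ref{EqnProgress}).

Let $v_1,\dots,v_l$ be those descendants exactly $k$ levels below $v$ for which $F_i=F\cap D(v_i)$ is non-empty; at the start of the induction there are none.
Put $p_i=p(v_i,F_i)$.
The inductive hypothesis and (\ref{EqnProgress}) give
\[ |p_i|\;\ge\;|\phi(v_i)|-ck\;\ge\;|\phi(v)|-3K. \]
Both $p_i$ and $\phi(v)\wedge\phi(v_i)$ lie in $I(a,\phi(v_i))$, and their meet is $\phi(v)\wedge p_i$.
By (\ref{EqnProgress}) and (\ref{EqnHyperbolic}), this meet is within $7K$ of $\phi(v)$.

Now $p(v,F)$ is the meet of the points $\phi(v)\wedge\phi(y)$, $y\in F_0$, and the points $\phi(v)\wedge p_i$.
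These lie in $I(a,\phi(v))$ and number at most $A^{k+1}$.
Lemma \ref{LemmaMeet} and the choice of $k$ give (\ref{EqnInduction}). \qed

\begin{proposition}[Existence of cuts] \label{PropCuts}
If $Z$ is thin and contains a bi-infinite geodesic, then the cuts of $Z$ have positive $\mu$-measure.
\end{proposition}
\Pf Let the geodesic run from $\xi_0$ to $\xi_1$, and take vertices $x,y$ on it, in that order.
There are an $r$, depending only on the hyperbolicity constant, and a neighborhood $O_1$ of $\xi_1$, so that every geodesic from $x$ to a vertex of $O_1$ passes within $r$ of $y$.
Thus the vertices of $O_1$ are covered by the sets $D(v)$ with $d_Z(v,y)\le r$.

The set $H=\{w:x\notin w,\;y\in w\}$ has measure $d(\phi(x),\phi(y))$.
If $w\in H$ omits a vertex of $O_1$, then for one of these $v$ either $v\notin w$, or else $v\in w$ and $D(v)\not\subset w$.
By Lemma \ref{LemmaDescendants}, such $w$ have total measure at most $C_1=A^{r+1}(Kr+C_0)$.
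Exchange $x$ with $y$ and pass to complements.
This gives a neighborhood $O_0$ of $\xi_0$ so that the $w\in H$ containing a vertex of $O_0$ also have measure at most $C_1$.
All other members of $H$ are cuts.
Since $C_1$ is independent of $x$ and $y$, we may choose them with $d(\phi(x),\phi(y))>2C_1$. \qed

The section ends with an example, in which the orbits are as large as possible but the action is not cocompact.

\medskip
\noindent\underline{\sl Proof of Theorem \ref{ThmLOne}} \;
Let $G=\PU(n,1)$, and give $\BB^n$ holomorphic sectional curvature $-4$.
For $n=2,3$ there is a compact quotient manifold $\Lambda\backslash\BB^n$ with a non-constant holomorphic map to a curve of genus at least $2$, by work of Livn\'e and Deraux; see \cite{De}, \cite{DL}.
The image of $\Lambda$ in the surface group has finite index, so $\Lambda$ maps onto the free group of rank $2$.
Let $\Lambda_0$ be the kernel and $N_0=\Lambda_0\backslash\BB^n$.
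Then $\lambda_0(N_0)>0$, since the deck group is non-amenable \cite{Br}.
Also $N_0$ has a domain $E$ with compact boundary such that both $E$ and its complement have infinite volume.

Let $\chi$ be smooth and equal to $1_E$ outside a compact set, and put $h=\chi-\triangle^{-1}\triangle\chi$, with the inverse taken in $L^2(N_0)$.
Then $h$ is harmonic of finite energy, and $s=1_E-h$ is in $L^2$.
In particular $h$ is not constant.

Give $\Omega=\Lambda_0\backslash G$ the invariant measure that projects to the volume of $N_0$.
For a function $f$ on $N_0$ and $x\in\BB^n$, define $f_x(g)=f(gx)$ on $\Omega$.
Because $\partial E$ is compact, the functions $F(x)=(1_E)_x$ lie in a single affine space over $L^1(\Omega)$.
Right translation is an isometric action of $G$ on this space, and $F$ is equivariant.

Fix $x$.
The map $y\mapsto h_y-h_x$ is harmonic with values in $L^2(\Omega)$.
The functions
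\[ q(y)=\|h_y-h_x\|_2^2, \qquad l(y)=\int_\Omega(h_y-h_x)\,s_x \]
are invariant under the stabilizer of $x$, hence radial, and they vanish at $x$.
Since $l$ is harmonic, it is zero.
By symmetry, $h_y-h_x$ is also orthogonal to $s_y$.
Next, $\triangle q=2\int_{N_0}|\nabla h|^2$ is a positive constant, as is $\triangle\log\cosh d(x,\cdot)=2n$.
So $q=\kappa\log\cosh d(x,\cdot)$ with $\kappa>0$ independent of $x$.
As $F(x)-F(y)$ takes only the values $0,\pm1$,
\[ \|F(x)-F(y)\|_1=\|F(x)-F(y)\|_2^2=\kappa\log\cosh d(x,y)+\|s_x-s_y\|_2^2. \]
The last term is at most $4\|s\|_2^2$.
Dividing the measure by $\kappa$ proves the theorem. \qed

\section{Pluriharmonic functions from measured families of cuts} \label{SectionKahler}

Assume $(*)$.
By cocompactness, $N$ has bounded geometry and contains a bi-infinite geodesic.
We use the following results of Ancona \cite{An1}, \cite{An2}, valid on Gromov hyperbolic manifolds of bounded geometry with $\lambda_0>0$.
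Brownian motion from $x$ converges almost surely to a point of $\partial N$, with law $\nu_x$.
As $x\to\xi\in\partial N$, the measures $\nu_x$ converge weakly to the point mass at $\xi$.
If $\mathcal{G}$ is the Green's function and $x_0\in N$, then
\[ \frac{d\nu_x}{d\nu_{x_0}}(\xi)\;=\;\lim_{y\to\xi}\frac{\mathcal{G}(x,y)}{\mathcal{G}(x_0,y)}. \]
Finally $\mathcal{G}(x,y)\le C_r\,\mathcal{G}(x,x_0)\,\mathcal{G}(x_0,y)$ whenever a geodesic $[x,y]$ passes within $r$ of $x_0$ and the three points are at least $1$ apart.
It follows that, if $S\subset\partial N$ and $V\subset N\cup\partial N$ are disjoint closed sets,
\begin{equation}
\nu_x(S)\;\le\;C\min\{1,\mathcal{G}(x,x_0)\} \qquad\text{for } x\in V\cap N. \label{EqnAncona}
\end{equation}
The right side is in $L^2(N)$, because $\lambda_0(N)>0$.

Let $\mu$ be any $\Gamma$-invariant Borel measure on $W$ for which the sets $\{w:\gamma\in w,\;\gamma'\notin w\}$ have finite measure.
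Choose $\psi\in C_c^\infty(Y)$, $\psi\ge0$, whose translates $\psi_\gamma=\psi\circ\gamma^{-1}$ sum to $1$.
For a $\Gamma$-invariant function $F$ on $Y\times W$, define
\[ \av{F}\;=\;\int_W\int_Y\psi\,F\;dV\,d\mu. \]
Points of $Y\times W$ are written $(x,x',w)$.
All differential and integral operators below act in the variable $x\in N$.

\begin{lemma} \label{LemmaAverage}
{\rm(i)} If $F\ge0$ is invariant and $k\ge0$ is a symmetric $\Gamma$-invariant kernel on $N$, then
\[ \av{\int_Nk(x,y)F(y,x',w)\,dy}\;=\;\av{F(x,x',w)\int_Nk(x,y)\,dy}. \]
{\rm(ii)} If $T$ is an invariant vector field tangent to $N$, smooth in $x$, with $\av{|T|}$ and $\av{|\Div T|}$ finite, then $\av{\Div T}=0$.
\end{lemma}
\Pf For (i), insert $1=\sum_\gamma\psi_\gamma(y,x')$ on the left and change variables by $\gamma$ in each term.
This replaces the weight $\psi(x,x')$ by $\psi(y,x')$, which gives the right side.
For (ii), integrate by parts and make the same change of variables:
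\[ -\av{\Div T}=\iint d\psi(T)=\sum_\gamma\iint\psi_\gamma\,d\psi(T)=\sum_\gamma\iint\psi\,d\psi_{\gamma^{-1}}(T)=0. \]
Only finitely many terms are non-zero, and each converges because $\av{|T|}<\infty$. \qed

Balls of a fixed radius in $N$ have volume bounded above and below.
Taking $k$ to be the indicator of $\{d(x,y)\le r\}$, we see from (i) that $\av{F}$ is comparable to $\av{\int_{B(x,r)}F}$.
Thus interior $L^2$ estimates on balls of $N$ give the corresponding estimates for $\av{\cdot}$.

Smooth out the sets $w$ by putting
\[ \chi(x,x',w)\;=\;\sum_{\gamma\in w}\psi_\gamma(x,x'). \]
This function is invariant, takes values in $[0,1]$, and has bounded derivatives.
Its derivatives vanish on $\supp\psi$ unless $w$ separates the finite set of those $\gamma$ for which $\supp\psi_\gamma$ meets $\supp\psi$.
Such $w$ have finite measure, so $\av{|\nabla\chi|^2}$ and $\av{(\triangle\chi)^2}$ are finite.
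For $i=0,1$, let $U_i(x',w)$ be the open set of points of $\partial N$ near which $\chi(\cdot,x',w)$ is identically $i$.

\begin{proposition} \label{PropFamily}
There is an invariant measurable function $h$ on $Y\times W$ so that, for almost every $(x',w)$, the function $h(\cdot,x',w)$ is pluriharmonic on $N$ and
\begin{equation}
\nu_x(U_1(x',w))\;\le\;h(x,x',w)\;\le\;1-\nu_x(U_0(x',w)). \label{EqnBarrier}
\end{equation}
\end{proposition}
\Pf For $\lambda>0$, the operator $R_\lambda=\lambda(\lambda-\triangle)^{-1}$ has a positive, symmetric, invariant kernel of total mass $1$, since $N$ is stochastically complete.
Put $u_\lambda=R_\lambda\chi$ and $s=u_\lambda-\chi$.
Then
\[ 0\le u_\lambda\le1,\qquad \triangle u_\lambda=\lambda s,\qquad s=\lambda^{-1}R_\lambda\triangle\chi. \]

We begin with an energy bound.
By Jensen's inequality and Lemma \ref{LemmaAverage}(i), $\av{s^2}\le\lambda^{-2}\av{(\triangle\chi)^2}$ is finite.
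Since $\triangle s=\lambda s-\triangle\chi$, interior estimates show $\av{|\nabla s|^2}$ is finite as well.
Lemma \ref{LemmaAverage}(ii) therefore applies to $s\nabla u_\lambda$, and gives $\av{\nabla s\cdot\nabla u_\lambda}=-\lambda\av{s^2}\le0$.
So $\av{|\nabla u_\lambda|^2}\le\av{\nabla\chi\cdot\nabla u_\lambda}$, and hence
\begin{equation}
\av{|\nabla u_\lambda|^2}\;\le\;\av{|\nabla\chi|^2}. \label{EqnEnergy}
\end{equation}

Let $h$ be a weak-$*$ limit of $u_\lambda$ in $L^\infty(Y\times W)$ along a sequence $\lambda\to0$.
It is invariant.
Since $|\triangle u_\lambda|\le\lambda$, testing against a countable dense family of test functions on $N$ shows that $h(\cdot,x',w)$ is weakly harmonic for almost every $(x',w)$.
We take the representative that is smooth in $x$.
By (\ref{EqnEnergy}) and weak lower semicontinuity, $\av{|\nabla h|^2}$ is finite.
By interior estimates for harmonic functions, so is $\av{|\nabla^2h|^2}$.

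Next we check the boundary values.
If $B_t$ is Brownian motion from $x$, with generator $\triangle$, then
\[ u_\lambda(x,x',w)\;=\;\int_0^\infty\lambda e^{-\lambda t}\;\mathbb{E}\,\chi(B_t,x',w)\,dt. \]
On a path converging to a point of $U_i(x',w)$, the function $\chi$ is eventually equal to $i$.
Hence $\liminf u_\lambda\ge\nu_x(U_1)$ and $\limsup u_\lambda\le1-\nu_x(U_0)$ as $\lambda\to0$.
By Fatou's lemma these bounds pass to the weak-$*$ limit almost everywhere, and continuity in $x$ gives (\ref{EqnBarrier}).

It remains to use the K\"ahler form $\omega$ of $N$.
Define a vector field $T$ along $N$ by
\[ i_T\,\omega^n\;=\;d^ch\wedge dd^ch\wedge\omega^{n-2}. \]
It is invariant, because $\Gamma$ acts holomorphically and isometrically on $N$.
Since $h$ is harmonic, the $(1,1)$-form $dd^ch$ is primitive.
As $\omega$ is closed, we get
\[ (\Div T)\,\omega^n\;=\;dd^ch\wedge dd^ch\wedge\omega^{n-2}\;=\;-c_n\,|dd^ch|^2\,\omega^n \]
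with $c_n>0$.
The bounds on $\nabla h$ and $\nabla^2h$ allow us to apply Lemma \ref{LemmaAverage}(ii), and so $\av{|dd^ch|^2}=0$.
By invariance, $dd^ch=0$ on all of $N$ for almost every $(x',w)$. \qed

Now suppose $\Gamma$ acts geometrically on a median space $M$, and let $\mu$ be the measure of Section \ref{SectionMedian}.
For $x'\in N'$, let $Z_{x'}$ be the graph whose vertices are the $\gamma$ for which $\psi_\gamma(\cdot,x')$ is not identically zero.
Join two vertices when the corresponding functions are both positive at some point of $N$.
The sets $\{\psi_\gamma(\cdot,x')>0\}$ have bounded diameter, each meets a bounded number of the others, and they cover $N$ with a positive Lebesgue number.
So $Z_{x'}$ is connected, has bounded degree, and is quasi-isometric to $N$.

\begin{lemma} \label{LemmaSlices}
Each graph $Z_{x'}$ is thin.
\end{lemma}
\Pf The slice $N\times\{x'\}$ is isometrically embedded in $Y$, and both $Y$ and $M$ are quasi-isometric to $\Gamma$ through orbit maps.
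This gives ({\it a}).

For ({\it b}), first let $N'$ be a point, so that $\phi:Z_{x'}\to M$ is a quasi-isometry.
Given $p\in I(\phi(x),\phi(y))$, join $\phi(x)$ to $p$ and $p$ to $\phi(y)$ by chains as in Lemma \ref{LemmaChains}.
Their union lies in the interval and, parametrized by length, is a quasi-geodesic with uniform constants.
By the Morse lemma in $Z_{x'}$, it is at uniformly bounded Hausdorff distance from $\phi([x,y])$.
This proves ({\it b}).

Otherwise $Y$ is a product of rank one symmetric spaces.
Here we use a theorem of Fioravanti and Sisto \cite{FS}: on a product of bushy hyperbolic spaces, any two coarse medians are a bounded distance apart.
A hyperbolic space is bushy if every point is uniformly close to the center of an ideal triangle, as is the case in rank one symmetric spaces.
The median of $M$ is Lipschitz and finite sets generate finite median subalgebras, so it pulls back to a coarse median under the quasi-isometry $Y\to M$.
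The pullback is therefore boundedly close to the map $m_Y$ that takes the center of a triangle in each factor.
Now $I(p,q)=\{m(p,q,r):r\in M\}$.
For $y_1,y_2\in N\times\{x'\}$, the set $\{m_Y(y_1,y_2,z):z\in Y\}$ is at uniformly bounded Hausdorff distance from the geodesic joining $y_1$ to $y_2$.
With the Morse lemma in $N$, this proves ({\it b}). \qed

\noindent\underline{\sl Proof of Proposition \ref{PropMain}} \;
By Lemma \ref{LemmaSlices} and Proposition \ref{PropCuts}, the cuts of $Z_{x'}$ have positive measure for each $x'$.
If $w$ is such a cut, then $U_0(x',w)$ and $U_1(x',w)$ are both non-empty.
The set of pairs $(x',w)$ with this last property is Borel, as one sees from a countable base of $N\cup\partial N$, and it has positive measure by Fubini's theorem.
So it contains a pair for which the conclusion of Proposition \ref{PropFamily} holds. \qed

\noindent\underline{\sl Proof of Theorem \ref{ThmLattice}} \;
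If all factors are locally isomorphic to groups $\mathrm{SO}(k,1)$, then $G$ acts with finite kernel on a product of real hyperbolic spaces, and the required action is provided by \cite{CD}.

Conversely, let a uniform lattice $\Gamma$ act geometrically on a median space.
Then $\Gamma$ has the Haagerup property \cite{CDH}.
So does $G$, and therefore each simple factor is locally isomorphic to some $\mathrm{SO}(k,1)$ or $\mathrm{SU}(n,1)$; see \cite{CCJJV} for both implications.
Recall that $\mathrm{SU}(1,1)$ is locally isomorphic to $\mathrm{SO}(2,1)$.
If a factor $\mathrm{SU}(n,1)$ with $n\ge2$ occurs, the symmetric space has the form $\BB^n\times N'$, and $(*)$ holds because $G$ is connected.
Proposition \ref{PropMain} then gives a function on $\BB^n$ of the kind ruled out in the introduction. \qed

On a general $N$ we have no small holomorphic discs near the boundary.
In their place we compare $h$ with one of its translates.

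\begin{proposition} \label{PropDisc}
Assume $(*)$, with $N'$ a point and $N$ simply connected.
If a function $h$ as in Proposition \ref{PropMain} exists, then there is a proper holomorphic map with connected fibers from $N$ onto the unit disc.
\end{proposition}
\Pf Put $S=\partial N\setminus U_0$.
Then $0<h(x)\le\nu_x(S)$, the first inequality by the strong maximum principle.
The group $\Gamma$ is hyperbolic, and it is non-elementary because $\lambda_0(N)>0$.
So it has a loxodromic element with both fixed points in $U_0$.
A high power $\gamma$ of this element satisfies $\gamma S\cap S=\emptyset$.
Put $h'=h\circ\gamma^{-1}$, so that $0<h'(x)\le\nu_x(\gamma S)$.

Cover $N\cup\partial N$ by two closed sets, one disjoint from $S$ and the other from $\gamma S$.
By (\ref{EqnAncona}) we have $hh'\in L^2(N)$.
The Cheng--Yau estimate \cite{CY} gives $|\nabla h|\le Ch$ and $|\nabla h'|\le Ch'$.
Hence the forms
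\[ \beta=h\,\partial h', \qquad \eta=\partial h\wedge\partial h' \]
are square-integrable.
By pluriharmonicity, $\eta$ is closed and $d\beta=\eta+\bar\partial h\wedge\partial h'$.
Comparing types, we find
\[ d\left(\beta\wedge\bar\eta\wedge\omega^{n-2}\right)\;=\;\eta\wedge\bar\eta\wedge\omega^{n-2}. \]
The form in parentheses and its differential are both integrable.
By Gaffney's version of Stokes' theorem on complete manifolds \cite{Ga}, the right side has integral zero.
It is a fixed non-zero multiple of $|\eta|^2\omega^n$, so $\eta=0$.

Since $N$ is simply connected, $h$ is the real part of a non-constant holomorphic function $f$, and $df\wedge\partial h'=0$.
Near a smooth point of a reduced fiber $\{f=t\}$, we can write $f-t=z^k$ for a coordinate $z$.
There $dz\wedge\partial h'=0$, so $h'$ is locally constant along the fiber.
By continuity, $h'$ is constant on each connected component $L$ of each fiber.
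Thus $hh'$ is a positive constant on $L$.
But $hh'$ tends to $0$ at every point of $\partial N$, because $S$ and $\gamma S$ are disjoint.
Therefore $L$ is compact.

A holomorphic map whose fibers have only compact components has a Stein factorization \cite{Ca}.
That is, $f$ factors through a proper holomorphic surjection $\pi:N\to\Sigma$ with connected fibers, where $\Sigma$ is a normal complex space, here a Riemann surface.
The map $\pi$ is surjective on fundamental groups, so $\Sigma$ is simply connected.
The function $h$ descends to a bounded non-constant harmonic function on $\Sigma$, so $\Sigma$ is the disc. \qed

\noindent\underline{\sl Proof of Theorem \ref{ThmKahler}} \;
Cocompact Fuchsian groups act geometrically on median spaces \cite{CD}, and a finite kernel does not affect this.

Conversely, let $X$ be a compact K\"ahler manifold whose fundamental group $\Gamma$ is infinite, hyperbolic, and acts geometrically on a median space.
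The conclusion is clear if $X$ is a curve, so assume $\dim_{\mathbb{C}}X\ge2$.
Finite covers of $X$ have even first Betti number, so $\Gamma$ is not virtually cyclic.
It is therefore non-amenable, and the universal cover $N$ has $\lambda_0(N)>0$ by \cite{Br}.
Thus $(*)$ holds with $N'$ a point.

Propositions \ref{PropMain} and \ref{PropDisc} give a proper holomorphic map $\pi$ from $N$ onto the disc, with connected fibers.
Its fibers are the maximal compact connected analytic subsets of $N$, so $\Gamma$ permutes them and acts holomorphically on the disc.
This action is properly discontinuous because $\pi$ is proper, and cocompact because $\pi$ is onto.
Its kernel is therefore finite, and its image is a cocompact Fuchsian group. \qed

\begin{thebibliography}{99}

\bibitem{An1} A. Ancona, {\it Negatively curved manifolds, elliptic operators, and the Martin boundary}, Ann. of Math. {\bf 125} (1987).

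\bibitem{An2} A. Ancona, {\it Th\'eorie du potentiel sur les graphes et les vari\'et\'es}, in Lecture Notes in Math. {\bf 1427}, Springer, 1990.

\bibitem{ABR} D. Arapura, P. Bressler and M. Ramachandran, {\it On the fundamental group of a compact K\"ahler manifold}, Duke Math. J. {\bf 68} (1992).

\bibitem{Br} R. Brooks, {\it The fundamental group and the spectrum of the Laplacian}, Comment. Math. Helv. {\bf 56} (1981).

\bibitem{Ca} H. Cartan, {\it Quotients of complex analytic spaces}, in Contributions to Function Theory, Tata Institute, Bombay, 1960.

\bibitem{CD} I. Chatterji and C. Dru\c{t}u, {\it Median geometry for spaces with measured walls and for groups}, arXiv:1708.00254.

\bibitem{CDH} I. Chatterji, C. Dru\c{t}u and F. Haglund, {\it Kazhdan and Haagerup properties from the median viewpoint}, Adv. Math. {\bf 225} (2010).

\bibitem{CM} I. Chatterji and L. Messaci, {\it Median spaces with the strict separation property and superrigidity of actions}, arXiv:2610.27866.

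\bibitem{CY} S. Y. Cheng and S.-T. Yau, {\it Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. {\bf 28} (1975).

\bibitem{CCJJV} P.-A. Cherix, M. Cowling, P. Jolissaint, P. Julg and A. Valette, {\it Groups with the Haagerup Property}, Progress in Math. {\bf 197}, Birkh\"auser, 2001.

\bibitem{DG} T. Delzant and M. Gromov, {\it Cuts in K\"ahler groups}, in Progress in Math. {\bf 248}, Birkh\"auser, 2005.

\bibitem{DP} T. Delzant and P. Py, {\it Cubulable K\"ahler groups}, Geom. Topol. {\bf 23} (2019).

\bibitem{De} M. Deraux, {\it Forgetful maps between Deligne--Mostow ball quotients}, Geom. Dedicata {\bf 150} (2011).

\bibitem{DL} S. Dey and B. Liu, {\it Complex hyperbolic Kleinian groups of large critical exponents}, arXiv:2205.05127.

\bibitem{Fi} E. Fioravanti, {\it Superrigidity of actions on finite rank median spaces}, Adv. Math. {\bf 352} (2019).

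\bibitem{FS} E. Fioravanti and A. Sisto, {\it On uniqueness of coarse median structures}, arXiv preprint, 2025.

\bibitem{Ga} M. Gaffney, {\it A special Stokes's theorem for complete Riemannian manifolds}, Ann. of Math. {\bf 60} (1954).

\bibitem{Gr} M. Gromov, {\it Sur le groupe fondamental d'une vari\'et\'e k\"ahl\'erienne}, C. R. Acad. Sci. Paris S\'er. I Math. {\bf 308} (1989).

\bibitem{KS} N. Korevaar and R. Schoen, {\it Global existence theorems for harmonic maps to non-locally compact spaces}, Comm. Anal. Geom. {\bf 5} (1997).

\bibitem{Li} P. Li, {\it On the structure of complete K\"ahler manifolds with nonnegative curvature near infinity}, Invent. Math. {\bf 99} (1990).

\bibitem{Mo} N. Mok, {\it Harmonic forms with values in locally constant Hilbert bundles}, J. Fourier Anal. Appl., special issue (1995).

\bibitem{NR} T. Napier and M. Ramachandran, {\it Structure theorems for complete K\"ahler manifolds and applications to Lefschetz type theorems}, Geom. Funct. Anal. {\bf 5} (1995).

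\bibitem{We} B. Weber, {\it Topology of K\"ahler manifolds with weakly pseudoconvex boundary}, arXiv preprint, 2011.

\end{thebibliography}

\end{document}
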